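\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FL}{\mathcal{F}L}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Nf}{\mathfrak{N}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\les}{\lesssim}
\newcommand{\ld}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cj}{\overline}
\newcommand{\dt}{\partial_t}
\newcommand{\dx}{\partial_x}
\newcommand{\jb}[1]{\langle #1\rangle}

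\begin{document}

\title[Distributional solutions to the periodic cubic NLS]
{Rigidity and flexibility of distributional solutions to the periodic cubic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q55}
\keywords{nonlinear Schr\"odinger equation; fourth order NLS; unconditional uniqueness; non-existence; convex integration}

\begin{abstract}
We study the periodic cubic nonlinear Schr\"odinger equation (NLS) in $L^3_{t,x}$, the largest class in which the nonlinearity is an integrable function. We prove two results.
(i) On the circle, every distributional solution to the cubic NLS, or to the cubic fourth order NLS, is one of the standard global $L^2$-solutions. Hence the Cauchy problem is solvable if and only if the initial datum lies in $L^2$, and the solution is then unique. We assume neither Sobolev regularity nor approximability by smooth solutions. For the cubic NLS, the class $L^3_{t,x}$ is scaling critical.
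(ii) On $\T^d$, $d\ge4$, any two integrable functions are joined by a distributional solution to the cubic NLS. In particular, even the defocusing equation has nonzero solutions with compact support in time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The cubic NLS with quadratic or quartic dispersion}
This paper concerns the equation
\begin{equation}\label{NLS}
i\dt u=(-\Delta)^m u+\ld|u|^2u,\qquad (t,x)\in\R\times\T^d,
\end{equation}
where $\T=\R/(2\pi\Z)$ and $\ld=\pm1$. For $m=1$ it is the cubic nonlinear Schr\"odinger equation (NLS), and for $m=2$ it is the cubic fourth order NLS (4NLS).

On the circle, both equations are globally well-posed in $L^2$, by Bourgain \cite{Bou} for $m=1$ and by Oh-Tzvetkov \cite{OTz} for $m=2$. More precisely, each $u_0\in L^2(\T)$ launches a solution in $C(\R;L^2)\cap L^4_{\rm loc}(\R\times\T)$ with constant $L^2$-norm, and these solutions form a continuous flow on $H^s(\T)$ for every $s\ge0$. We call them the \emph{standard solutions}. They are constructed, and are unique, in an auxiliary function space. This leaves two basic questions. Are there other solutions with the same data? Are there solutions with data outside $L^2$?

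The first question is that of unconditional uniqueness, which goes back to Kato \cite{Kato}. Guo-Kwon-Oh \cite{GKO} proved uniqueness for the NLS in $C_tH^{1/6}(\T)$ by an infinite iteration of normal form reductions. Oh-Wang obtained it in the Fourier-Lebesgue class $C_t\FL^{3/2}(\T)$ \cite{OW2}, and noted that the $H^{1/6}$-result extends to the 4NLS \cite{OW}. Both classes are contained in $C_tL^3_x$.

For the second question, Guo-Oh \cite{GO} showed that the NLS has no solution in $C_tH^s$ with data in $H^s\setminus L^2$, $-\frac18<s<0$, \emph{among the limits of smooth solutions}. Oh-Wang \cite[Corollary 1.2]{OW} proved the same for the 4NLS when $-\frac9{20}<s<0$. The enhanced uniqueness of \cite{OW} for the renormalized 4NLS is likewise restricted to solutions that come with smooth approximating solutions.

Our goal is to answer both questions assuming only that the equation makes sense.

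\begin{definition}\label{DEF:sol}
Let $I$ be an open interval. A \emph{distributional solution} to \eqref{NLS} on $I$ is a function $u\in L^3_{\rm loc}(I\times\T^d)$ satisfying \eqref{NLS} in $\DD'(I\times\T^d)$.
\end{definition}

For such $u$, each Fourier coefficient $\ft u(t,n)$ agrees almost everywhere with a locally absolutely continuous function of $t$, and
\begin{equation}\label{coef}
\big|\dt\big(e^{i|n|^{2m}t}\,\ft u(t,n)\big)\big|\le\|u(t)\|_{L^3}^3 .
\end{equation}
We always use this representative. Thus $u(t)$ is a distribution for every $t\in I$, and $\|\ft u(t)\|_{\ell^\infty}$ is locally bounded.

\subsection{Rigidity on the circle}
In dimension one, Definition \ref{DEF:sol} produces no new solutions.

\begin{theorem}[Rigidity]\label{THM:1}
Let $d=1$, $m\in\{1,2\}$, and $\ld=\pm1$. Every distributional solution to \eqref{NLS} on an open interval $I$ is the restriction to $I$ of a standard solution. In particular, it belongs to $C(I;L^2(\T))$, conserves the $L^2$-norm, and extends globally in time.
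\end{theorem}

Since standard solutions are continuous in $L^2$ on all of $\R$, this settles the Cauchy problem.

\begin{corollary}[Existence and uniqueness]\label{COR:1}
In the setting of Theorem \ref{THM:1}, let $u_0\in\DD'(\T)$ and $T>0$. There is a distributional solution on $(0,T)$ with $u(t)\to u_0$ in $\DD'(\T)$ as $t\to0^+$ if and only if $u_0\in L^2(\T)$. In that case the solution is unique.
\end{corollary}

Corollary \ref{COR:1} contains the unconditional uniqueness results quoted above. It also gives non-existence for all data outside $L^2$, with no approximation hypothesis and no integrability assumption near $t=0$.

We briefly describe the proof. A frequency truncation of $u$ solves \eqref{NLS} up to an error which is small in $L^1_{t,x}$ and in no better space. We can therefore only use functionals whose gradients are bounded functions. The $L^2$-norm is not of this kind. For the 4NLS, we use the Fourier coefficients of the renormalized flow, which we show to be Lipschitz in $\FL^\infty$. The free bound \eqref{coef} is then sufficient.

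For the NLS, both $L^3_{t,x}$ and $\FL^\infty$ are invariant under the scaling $u\mapsto r\,u(r^2t,rx)$, and the Lipschitz estimate requires a subcritical bound on $u$. The main step is thus to prove that the mass of $u$ is bounded. We do this by showing that the Floquet discriminant of the Zakharov-Shabat operator \cite{ZS} is conserved. Spectral quantities were used in \cite{KVZ} to bound smooth solutions in rough norms. Here the difficulty is to justify their conservation. The gradient of the discriminant is made of transfer matrices, and these must be bounded at \emph{every} time, although $\|u(t)\|_{L^1}$ is not known to be bounded. The key is Lemma \ref{LEM:dec}, which represents $u(t)$ once from the past and once from the future, and pairs the two representations. This is in the spirit of Gagliardo's proof of the $L^1$-Sobolev inequality.

\begin{remark}
Adding a real multiple of $\|u(t)\|_{L^2}^2\,u$ to the nonlinearity only changes a distributional solution by a time-dependent phase. Hence Theorem \ref{THM:1} also applies to the renormalized (Wick ordered) equations. The solutions of infinite mass constructed for those equations, for example in \cite{GO,OW,Kwak,BLLZ,WN}, are not covered by Definition \ref{DEF:sol}: their nonlinearity is defined by a limiting procedure.
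\end{remark}

\subsection{Flexibility in higher dimensions}
On $\T^d$, $d\ge2$, unconditional uniqueness is known in Sobolev classes of sufficient regularity \cite{HS,Kis,CSZ}, for instance in $C_tH^1(\T^4)$. Our second theorem shows that, for distributional solutions, both conclusions of Corollary \ref{COR:1} fail in dimension four and higher.

\begin{theorem}[Flexibility]\label{THM:2}
Let $d\ge4$, $m=1$, $\ld=\pm1$, and $T>0$. For any $u_0,u_1\in L^1(\T^d)$, there is a distributional solution $u$ to \eqref{NLS} on $(0,T)$ such that $u(0^+)=u_0$ and $u(T^-)=u_1$ in $\DD'(\T^d)$, and
\[
\|u\|_{L^3((0,T)\times\T^d)}^3\le C_d\big(\|u_0\|_{L^1}+\|u_1\|_{L^1}\big).
\]
\end{theorem}

Varying $u_1$, we see that every datum in $L^1(\T^d)$ has infinitely many solutions. Joining $0$ to some $u_1\ne0$, then $u_1$ to $0$, and extending by zero, we obtain a nonzero solution with compact support in time.

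Christ \cite{Ch1} proved non-uniqueness for the one-dimensional NLS in negative Sobolev spaces. There the nonlinearity is only a limit of regularized nonlinearities, and Theorem \ref{THM:1} shows that some such extension is unavoidable. In Theorem \ref{THM:2}, the nonlinearity is the pointwise product. The focusing equation on $\R^d$, $d\ge4$, has the singular stationary solution $\sqrt{d-3}\,|x|^{-1}$. For the defocusing equation, we know of no earlier example of non-uniqueness with an integrable nonlinearity and smooth data.

The proof is an iteration of convex integration type \cite{DS,BV}, with errors concentrated in time as in \cite{CL}. Each error is cancelled by three families of high frequency waves whose resonant interaction feeds the zero mode. Such resonances were used for norm inflation in \cite{CK}. The new ingredient is the way the waves are switched on and off. By the Talbot effect, they refocus periodically on very small sets. At these times they can be created or removed at a negligible cost in $L^1$, although their mass is huge.

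\begin{remark}\label{REM:dim}
The construction needs two orthogonal families of frequencies, each of dimension at least two; see Remark \ref{REM:num}. We do not know whether rigidity or flexibility holds for $d=2,3$. We also do not claim that the solutions in Theorem \ref{THM:2} are bounded in $L^2$.
\end{remark}

Section \ref{SEC:2} collects notation and standard estimates. In Section \ref{SEC:mass} we bound the mass for the NLS, and in Section \ref{SEC:uniq} we prove Theorem \ref{THM:1}. Section \ref{SEC:pulse} constructs the building blocks for Theorem \ref{THM:2}, which is proved in Section \ref{SEC:flex}.

\section{Notations and basic estimates}\label{SEC:2}

Norms on $\T^d$ are taken with respect to normalized measure, and $\|f\|_{\FL^p}=\|\ft f\,\|_{\ell^p}$. A bound by $N^{a+}$ means a bound by $C_\varepsilon N^{a+\varepsilon}$ for every $\varepsilon>0$. We write
\[
L=i\dt+\Delta,\qquad S(t)=e^{it\Delta}.
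\]
A function of $(t,x)$ is called \emph{band-limited} if it is an absolutely continuous curve in a finite dimensional space of trigonometric polynomials.

Fix an even smooth function $0\le\psi\le1$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. For dyadic $N$, let $P_{\le N}$ be the multiplier on $\T$ with symbol $\psi(n/N)$, and let $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. We have
\begin{align}
\|P_{\le N}S(s)\|_{L^1\to L^1}&\les1, &&|s|\le N^{-2},\label{near}\\
\|P_NS(s)\|_{L^1\to L^\infty}+\|P_N^2S(s)\|_{L^1\to L^\infty}&\les\min(N,|s|^{-\frac12}), &&|s|\le2N^{-1}.\label{disp}
\end{align}
The first bound follows from Poisson summation. The second follows by summation by parts from van der Corput's inequality
$|\sum_{a\le n<b}e^{i(nx-n^2s)}|\les(b-a)|s|^{1/2}+|s|^{-1/2}$;
see \cite[Theorem 2.2]{GK}.

We use the divisor bound: a nonzero integer $\mu$ has $|\mu|^{0+}$ divisors. We also use the periodic Strichartz estimates \cite{Bou}: for $f$ on $\T$ with frequencies in $[-N,N]$,
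\begin{equation}\label{Str}
\|S(t)f\|_{L^4([0,2\pi]\times\T)}\les\|f\|_{L^2},\qquad
\|S(t)f\|_{L^6([0,2\pi]\times\T)}\les N^{0+}\|f\|_{L^2}.
\end{equation}
Lastly, for scalar functions of time and $0<T\le1$, \cite[Lemma 2.1]{GTV} gives
\begin{equation}\label{GTV}
\Big\|\psi(t/T)\int_0^tF(t')\,dt'\Big\|_{H^{5/8}(\R)}\les T^{\frac1{24}}\|F\|_{H^{-1/3}(\R)}.
\end{equation}

\section{Mass bound for the cubic NLS}\label{SEC:mass}

In this section $d=m=1$, and we prove the following.

\begin{proposition}\label{PROP:mass}
If $u$ is a distributional solution on $I$, then $\sup_{t\in I}\|u(t)\|_{L^2}<\infty$.
\end{proposition}

\subsection{A decomposition at a fixed time}
We start with a linear estimate.

\begin{lemma}\label{LEM:dec}
Let $0<c\le1$, and let $y$ be band-limited on $[-c,c]\times\T$ with
\[
\|Ly\|_{L^1_{t,x}}+\|y\|_{L^3_tL^2_x}\le B.
\]
Then $y(0)$ is a finite dyadic sum $q_1+\sum_{N\ge2}q_N$, where $\ft q_N$ is supported in $\{N/2\le|n|\le2N\}$ for $N\ge2$, and
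\begin{equation}\label{dec}
\|q_1\|_{L^1}+\sum_{N\ge2}N^{-1}\|q_N\|_{L^\infty}+\Big(\sum_{N\ge2}N^{-1}\|q_N\|_{L^2}^2\Big)^{\frac12}\les_cB.
\end{equation}
\end{lemma}

\begin{proof}
Implicit constants may depend on $c$. Put $f=Ly$, $g(s)=\|f(s)\|_{L^1}$, and $v(s)=S(-s)y(s)$. Then $v'=h:=-iS(-s)f(s)$. Let $\chi_N(s)=1-N|s|/c$. Averaging the fundamental theorem of calculus over $[-c/N,0]$ and over $[0,c/N]$ gives
\begin{equation}\label{two}
P_Ny(0)=A_N^-+B_N+C_N=A_N^+-D_N .
\end{equation}
Here $A_N^-$ and $A_N^+$ are the averages of $P_Nv$ over these two intervals, and
\[
B_N=\int_{-c/N^2}^0\chi_NP_Nh\,ds,\quad
C_N=\int_{-c/N}^{-c/N^2}\chi_NP_Nh\,ds,\quad
D_N=\int_0^{c/N}\chi_NP_Nh\,ds.
\]
The same averaging over $[0,c]$ shows that $\|y(0)\|_{\FL^\infty}\les B$. We set
\[
q_1=P_{\le1}y(0)+\sum_{N\ge2}B_N,\qquad q_N=A_N^-+C_N\quad(N\ge2).
\]

\smallskip\noindent
$\bullet$ {\bf The terms $B_N$.}
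For $-c/4\le s<0$, let $M$ be the largest dyadic number with $|s|\le cM^{-2}$. The integrand of $\sum_NB_N$ at time $s$ is
\[
\Big(P_{\le M}-P_{\le1}-\frac{|s|}c\sum_{2\le N\le M}NP_N\Big)h(s).
\]
By \eqref{near}, its $L^1$-norm is $\les g(s)$. Hence $\|q_1\|_{L^1}\les B$.

\smallskip\noindent
$\bullet$ {\bf The terms $A_N^\pm$.}
H\"older's inequality in time gives $\|A_N^\pm\|_{L^2}\les N^{1/3}B$, and so $\|A_N^\pm\|_{L^\infty}\les N^{5/6}B$. Both bounds are summable in \eqref{dec}.

\smallskip\noindent
$\bullet$ {\bf The terms $C_N$.}
Define
\[
\gamma_N=\int_{c/N^2\le|s|\le c}|s|^{-\frac12}g(s)\,ds.
\]
Summing in $N$ first, we find $\sum_NN^{-1}\gamma_N\les B$. By \eqref{disp}, $\|C_N\|_{L^\infty}\les\gamma_N$, which is the required $L^\infty$-bound.

For the $L^2$-bound, we use both representations in \eqref{two}:
\[
\|C_N\|_{L^2}^2=\jb{C_N,A_N^+-A_N^-}-\jb{C_N,B_N+D_N}.
\]
Let $-c/N\le s\le-c/N^2\le s'\le c/N$. By \eqref{disp},
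\[
|\jb{P_Nh(s),P_Nh(s')}|\les\min(N,|s-s'|^{-\frac12})\,g(s)g(s')\les|s|^{-\frac12}g(s)g(s').
\]
In the last step we used that either $s'-s\ge|s|/2$ or $|s|\le2c/N^2$. Therefore $|\jb{C_N,B_N+D_N}|\les B\gamma_N$, and
\[
\|C_N\|_{L^2}^2\les N^{\frac23}B^2+B\gamma_N .
\]
Multiplying by $N^{-1}$ and summing, we obtain \eqref{dec}.
\end{proof}

\subsection{Transfer matrices}
For $q\in L^1(\T)$ and $\kappa>0$, set
\[
\Lambda=\begin{pmatrix}\kappa&0\\0&-\kappa\end{pmatrix},\qquad
Q[q]=\begin{pmatrix}0&q\\ \ld\cj q&0\end{pmatrix}.
\]
Let $\Psi(x,x')$ solve $\dx\Psi=(\Lambda+Q[q])\Psi$ with $\Psi(x',x')={\rm Id}$. The discriminant
\[
D(\kappa;q)=\operatorname{tr}\Psi(2\pi,0)
\]
is continuous in $q\in L^1(\T)$.

\begin{lemma}\label{LEM:tr}
Let $q=q_1+\sum_{N\ge2}q_N$ be as in Lemma \ref{LEM:dec}, with the left-hand side of \eqref{dec} at most $B$. Then $|\Psi(x,x')|\le C(B,\kappa)$ for $0\le x'\le x\le2\pi$.
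\end{lemma}

\begin{proof}
We remove the $q_N$ one at a time by changes of variables, as in the classical theory of asymptotic integration \cite{HL}. For $N\ge2$, let
\[
Q_N=Q[q_N],\qquad W_N=Q[\dx^{-1}q_N],\qquad \Sigma_N=\sum_{2\le M\le N}Q_M,
\]
and put $\Sigma_1=0$. By Bernstein's inequality, $\|W_N\|_{L^p}\les N^{-1}\|q_N\|_{L^p}$. Define $G_1={\rm Id}$ and $G_N=e^{W_N}G_{N/2}$. Since $\sum_N\|W_N\|_{L^\infty}\les B$, the matrices $G_N^{\pm1}$ are bounded by $C(B)$.

Let $R_N=G_N^{-1}(\Sigma_NG_N-G_N')$. The product rule gives
\[
R_N=R_{N/2}+G_N^{-1}E_NG_{N/2},
\]
where
\[
E_N=[\Sigma_{N/2},e^{W_N}-{\rm Id}]+Q_N(e^{W_N}-{\rm Id})+\big(W_N'-(e^{W_N})'\big).
\]
From the power series of the exponential, $|E_N|\les_B|W_N|\sum_{2\le M\le N}|Q_M|$. With $b_N=N^{-1/2}\|q_N\|_{L^2}$, the Cauchy-Schwarz inequality and Schur's test give
\[
\sum_N\|E_N\|_{L^1}\les_B\sum_{2\le M\le N}\Big(\frac MN\Big)^{\frac12}b_Mb_N\les B^2.
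\]
Let $G$ and $R$ denote $G_N$ and $R_N$ for the last $N$ in the sum. Then $\|R\|_{L^1}\le C(B)$, and
\[
\dx(G^{-1}\Psi)=\big(G^{-1}(\Lambda+Q[q_1])G+R\big)G^{-1}\Psi .
\]
The coefficient is bounded in $L^1$, so Gronwall's inequality completes the proof.
\end{proof}

The next lemma recovers the mass from the discriminant.

\begin{lemma}\label{LEM:asy}
If $q\in L^3(\T)$, then
\[
\lim_{\kappa\to\infty}2\kappa\big(e^{-2\pi\kappa}D(\kappa;q)-1\big)=\ld\int_0^{2\pi}|q|^2dx .
\]
\end{lemma}

\begin{proof}
Let $(\alpha,\beta)$ be a column of $e^{-\kappa x}\Psi(x,0)$. Then
\begin{align*}
\beta(x)&=\beta(0)e^{-2\kappa x}+\ld\int_0^xe^{-2\kappa(x-z)}\cj q(z)\alpha(z)\,dz,\\
\alpha(x)&=\alpha(0)+\beta(0)\int_0^xq(z)e^{-2\kappa z}dz+\ld\,\mathcal K\alpha(x),
\end{align*}
where
\[
\mathcal K\alpha(x)=\int_0^xq(z)\int_0^ze^{-2\kappa(z-z')}\cj q(z')\alpha(z')\,dz'dz.
\]
By Young's inequality, $\mathcal K$ has norm $O(\kappa^{-1})$ on $L^\infty(0,2\pi)$. For the first column, we get $\alpha(2\pi)=1+\ld\,\mathcal K1(2\pi)+O(\kappa^{-2})$. Moreover $2\kappa\,\mathcal K1(2\pi)\to\int_0^{2\pi}|q|^2$, since $2\kappa e^{-2\kappa z}\ind_{z>0}$ is an approximate identity. For the second column, H\"older's inequality gives $\|\alpha\|_{L^\infty}=O(\kappa^{-2/3})$, and then $\beta(2\pi)=O(\kappa^{-4/3})$. Adding the two diagonal entries proves the lemma.
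\end{proof}

\subsection{Proof of Proposition \ref{PROP:mass}}
After dividing $u$ by $\sqrt2$, we may assume that $Lu=2\ld|u|^2u$. Fix $\kappa>0$, and fix $t_1<t_2$ in $I$ with $u(t_1),u(t_2)\in L^3(\T)$. The function $y=P_{\le K}u$ is band-limited. Its error
\[
e_K=Ly-2\ld|y|^2y=2\ld\big(P_{\le K}(|u|^2u)-|y|^2y\big)
\]
tends to $0$ in $L^1([t_1,t_2]\times\T)$ as $K\to\infty$.

On a neighborhood of $[t_1,t_2]$, the norms $\|Ly\|_{L^1_{t,x}}$ and $\|y\|_{L^3_tL^2_x}$ are bounded uniformly in $K$. By Lemmas \ref{LEM:dec} and \ref{LEM:tr}, the transfer matrices of $y(t)$ are bounded uniformly in $K$ and $t\in[t_1,t_2]$.

Consider the Lax pair
\[
\mathsf U=\Lambda+Q[y],\qquad
\mathsf V=i\begin{pmatrix}2\kappa^2-\ld|y|^2&2\kappa y+\dx y\\ \ld(2\kappa\cj y-\dx\cj y)&\ld|y|^2-2\kappa^2\end{pmatrix}.
\]
Direct computation gives $\dt\mathsf U-\dx\mathsf V+[\mathsf U,\mathsf V]=Q[-ie_K]$. We also have
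\begin{align*}
\dt\Psi(2\pi,0)&=\int_0^{2\pi}\Psi(2\pi,x)\,\dt\mathsf U\,\Psi(x,0)\,dx,\\
\dx\big(\Psi(2\pi,x)\mathsf V\Psi(x,0)\big)&=\Psi(2\pi,x)\big(\dx\mathsf V-[\mathsf U,\mathsf V]\big)\Psi(x,0).
\end{align*}
Since $\mathsf V$ is periodic, the boundary terms form a commutator and have zero trace. Hence, for almost every $t$,
\[
\Big|\frac d{dt}D(\kappa;y(t))\Big|=\Big|\operatorname{tr}\int_0^{2\pi}\Psi(2\pi,x)\,Q[-ie_K]\,\Psi(x,0)\,dx\Big|\le C\|e_K(t)\|_{L^1},
\]
with $C$ independent of $K$. Integrating and letting $K\to\infty$, we obtain $D(\kappa;u(t_1))=D(\kappa;u(t_2))$ for every $\kappa>0$.

By Lemma \ref{LEM:asy}, $\|u(t)\|_{L^2}$ is constant on the set of times at which $u(t)\in L^3$. This set has full measure. Since the Fourier coefficients are continuous in $t$, Fatou's lemma bounds $\|u(t)\|_{L^2}$ by the same constant for all $t\in I$.\qed

\section{Uniqueness on the circle}\label{SEC:uniq}

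Let $d=1$ and $m\in\{1,2\}$. As in \cite{GO,OW}, we pass to the Wick ordered equation
\begin{equation}\label{Wick}
i\dt u=(-\dx^2)^mu+\ld\,\Nf(u),\qquad\Nf(u)=\big(|u|^2-2\|u\|_{L^2}^2\big)u .
\end{equation}
If $u$ is the standard solution with $u(0)=f$, then $\Phi_tf:=e^{2i\ld t\|f\|_{L^2}^2}u(t)$ solves \eqref{Wick}. The maps $\Phi_t$ form a continuous flow on $H^s(\T)$ for every $s\ge0$. Throughout this section,
\[
p=2\ \text{ if }m=1,\qquad p=\infty\ \text{ if }m=2 .
\]

\subsection{A Lipschitz estimate in $\FL^\infty$}
The next estimate is a variant of the Fourier-Lebesgue theory of \cite{Ch2,GH}.

\begin{proposition}\label{PROP:Lip}
For each $R>0$ there is $T_R>0$ such that
\[
\|\Phi_tf-\Phi_tg\|_{\FL^\infty}\les\|f-g\|_{\FL^\infty},\qquad|t|\le T_R,
\]
for all smooth $f$ and $g$ with $\FL^p$-norms at most $R$.
\end{proposition}

\begin{proof}
In the variables $v_n(t)=e^{in^{2m}t}\,\ft u(t,n)$, equation \eqref{Wick} reads $i\dt v_n=\ld\,\mathcal T_n(v,v,v)$, where
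\[
\mathcal T_n(v^1,v^2,v^3)=\sum_{j,l\ne0}e^{-i\phi t}\,v^1_{n+j}\,\cj{v^2_{n+j+l}}\,v^3_{n+l}-v^1_n\cj{v^2_n}v^3_n
\]
and $\phi=(n+j)^{2m}-(n+j+l)^{2m}+(n+l)^{2m}-n^{2m}$. If $m=1$, then $\phi=-2jl$. If $m=2$, then
\[
\phi=-jl\,\big(n^2+(n+j)^2+(n+l)^2+(n+j+l)^2+2(2n+j+l)^2\big).
\]
In both cases $jl$ divides $\phi$, and $|\phi|\gtrsim|jl|^m$.

Let $\beta=0$ if $m=1$ and $\beta=\frac35$ if $m=2$. We claim that, uniformly in $n$,
\begin{equation}\label{count}
\sum_{j,l\ne0}\frac{|\phi|^\beta}{\jb{\tau+\phi}^{5/4}}\les\jb\tau^{\frac23},\qquad\tau\in\R.
\end{equation}
By the divisor bound, each value $\mu$ of $\phi$ is attained $|\mu|^{0+}$ times. So the terms with $|\phi|\le2\jb\tau$ contribute $\jb\tau^{\beta+}$. The remaining terms contribute $\les\sum|\phi|^{\beta-5/4}\les\sum|jl|^{-5/4}$. This proves \eqref{count}.

Let $a_{jl}=v^1_{n+j}\cj{v^2_{n+j+l}}v^3_{n+l}$ and $h\in H^{1/3}(\R)$. Then
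\[
|\jb{e^{-i\phi t}a_{jl},h}|\les\|a_{jl}\|_{H^{5/8}}\Big(\int\frac{|\ft h(\tau)|^2}{\jb{\tau+\phi}^{5/4}}\,d\tau\Big)^{\frac12}.
\]
We sum using the Cauchy-Schwarz inequality and \eqref{count}. Since $H^{5/8}(\R)$ is an algebra, this gives
\[
\|\mathcal T_n\|_{H^{-1/3}}^2\les\sum_{j,l\ne0}|\phi|^{-\beta}\,\|v^1_{n+j}\|^2\|v^2_{n+j+l}\|^2\|v^3_{n+l}\|^2+\prod_{i=1}^3\|v^i_n\|^2,
\]
with all norms on the right taken in $H^{5/8}$.

If $m=2$, then $\sum|\phi|^{-\beta}\les\sum|jl|^{-6/5}<\infty$. If $m=1$, we use that, for fixed $n$, any two of the three frequencies determine $(j,l)$. Write $X^r=\ell^r_nH^{5/8}_t$. In both cases we conclude that
\begin{equation}\label{tri}
\|\mathcal T(v^1,v^2,v^3)\|_{\ell^r_nH^{-1/3}_t}\les\|v^i\|_{X^r}\prod_{i'\ne i}\|v^{i'}\|_{X^p},\qquad r\in\{p,\infty\},\ \ i=1,2,3 .
\end{equation}

By \eqref{GTV} and \eqref{tri} with $r=p$, the map
\[
v\longmapsto\psi(t)\ft f-i\ld\,\psi(t/T)\int_0^t\mathcal T(v,v,v)\,dt'
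\]
is a contraction on a ball of radius $CR$ in $X^p$ when $T=T_R$ is small. The same bounds on short subintervals show that a solution in $X^p$ is unique on $[-T,T]$. After multiplication by a time cutoff, the smooth solution $\Phi_tf$ gives an element of $X^p$. It therefore agrees with the fixed point on $[-T,T]$.

Let $v$ and $w$ be the fixed points for $f$ and $g$. By \eqref{tri} with $r=\infty$,
\[
\|v-w\|_{X^\infty}\les\|f-g\|_{\FL^\infty}+T^{\frac1{24}}R^2\|v-w\|_{X^\infty}.
\]
We absorb the last term and use $H^{5/8}(\R)\subset L^\infty(\R)$.
\end{proof}

The usual telescoping argument for Lipschitz flows (cf.\ \cite[Chapter 2]{Bre}) turns this into stability under forcing in $L^1$.

\begin{lemma}\label{LEM:err}
Let $y$ be band-limited with $\sup_s\|y(s)\|_{\FL^p}\le R$, and set
\[
e=i\dt y-(-\dx^2)^my-\ld\,\Nf(y).
\]
Then, for $|t-t_0|\le T_{2R}$,
\[
\|y(t)-\Phi_{t-t_0}y(t_0)\|_{\FL^\infty}\les\Big|\int_{t_0}^t\|e(s)\|_{L^1}\,ds\Big| .
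\]
\end{lemma}

\begin{proof}
Suppose $t>t_0$; the other case is identical. The values $y(s)$, $s\in[t_0,t]$, form a compact set of trigonometric polynomials. Hence, in $H^1(\T)$ and uniformly in $s$,
\[
y(s')-\Phi_{s'-s}y(s)=-i\int_s^{s'}e(t')\,dt'+o(s'-s)\qquad\text{as }s'\downarrow s .
\]
In particular $\|\Phi_{s'-s}y(s)\|_{\FL^p}\le2R$ when $s'-s$ is small. Proposition \ref{PROP:Lip} gives
\[
\|\Phi_{t-s'}y(s')-\Phi_{t-s}y(s)\|_{\FL^\infty}\les\int_s^{s'}\|e\|_{L^1}\,dt'+o(s'-s).
\]
Sum over a partition of $[t_0,t]$ and let the mesh tend to zero.
\end{proof}

\subsection{Proof of Theorem \ref{THM:1}}
Choose $t_0\in I$ with $u(t_0)\in L^2$. Since $\|u(t)\|_{L^2}^2$ is locally integrable in $t$, we can define
\[
\wt u(t)=\exp\Big(2i\ld\int_{t_0}^t\|u(s)\|_{L^2}^2\,ds\Big)u(t).
\]
This function belongs to $L^3_{\rm loc}$ and solves \eqref{Wick}. Let $J\subset I$ be a compact interval containing $t_0$. Then $R:=\sup_{t\in J}\|\wt u(t)\|_{\FL^p}$ is finite, by Proposition \ref{PROP:mass} if $m=1$ and by \eqref{coef} if $m=2$.

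Apply Lemma \ref{LEM:err} to $y=P_{\le K}\wt u$. The error is $\ld\big(P_{\le K}\Nf(\wt u)-\Nf(y)\big)$, which tends to $0$ in $L^1(J\times\T)$ because $y\to\wt u$ in $L^3(J\times\T)$. Also $y(t_0)\to\wt u(t_0)$ in $L^2$. Letting $K\to\infty$, we find
\[
\wt u(t)=\Phi_{t-t_0}\wt u(t_0)\qquad\text{for }t\in J,\ |t-t_0|\le T_{2R}.
\]
In particular, $\wt u(t)\in L^2$ at these times. We may thus repeat the argument with the same time step and cover $J$. As $J$ is arbitrary, the identity holds on $I$. The mass is therefore constant, and removing the phase shows that $u$ is a standard solution.\qed

\section{Construction of pulses}\label{SEC:pulse}

From now on $d\ge4$ and $m=1$. We write
\[
\RR(u)=Lu-\ld|u|^2u .
\]
Let $\MM$ be the Banach space of measures on $\R\times\T^d$ of the form $\mu=F+\sum_j\delta_{t_j}\otimes b_j$, where the $t_j$ are distinct and
\[
\|\mu\|_\MM=\|F\|_{L^1(\R\times\T^d)}+\sum_j\|b_j\|_{L^1(\T^d)}<\infty .
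\]
A jump of $u$ by $b$ at time $t_j$ contributes $i\delta_{t_j}\otimes b$ to $Lu$.

The following proposition provides a short pulse whose only effect is a prescribed jump.

\begin{proposition}\label{PROP:pulse}
For every $b\in L^1(\T^d)$ and $\rho>0$, there is $w\in L^3(\R\times\T^d)$, supported in $\{|t|\le\rho\}$, such that
\[
\|w\|_{L^3}^3\le C_d\|b\|_{L^1}+\rho,\qquad\|\RR(w)-\delta_0\otimes b\|_\MM\le\rho .
\]
\end{proposition}

\subsection{The periodic profile}
We work in fast variables $(s,y)\in\R\times\T^d$, with $y'=(y_1,y_2)$ and $y''=(y_3,y_4)$. For a large integer $N$, let
\[
K(s,z)=N^{-\frac12}\sum_{n=1}^Ne^{i(nz-n^2s)},\qquad U(s,z_1,z_2)=K(s,z_1)K(s,z_2).
\]
Given $\theta\in[0,2\pi]$, define
\[
W_1=U(s,y'),\qquad W_2=U(s-\theta,y''),\qquad W_3=W_1W_2,
\]
and $W=W_1+W_2+W_3$. Each $W_j$ solves $LW_j=0$ and is $2\pi$-periodic in $s$. Since the Dirichlet kernel has $L^1$-norm $O(\log N)$,
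\begin{equation}\label{focus}
\|W_1(0)\|_{L^1}+\|W_2(\theta)\|_{L^1}+\|W_3(0)\|_{L^1}\les N^{-1+}.
\end{equation}
The time shift $\theta$ keeps the two factors of $W_3$ from focusing together. For $F$ that is $2\pi$-periodic in $s$, let
\[
\DD_{s_0}F=\int_0^{2\pi}S(s_0-s)F(s)\,ds .
\]

\begin{lemma}\label{LEM:prof}
There exist $\theta\in[0,2\pi]$ and trigonometric polynomials $F_1,F_2$ in $(s,y_1,\dots,y_4)$, with spatial frequencies $O(N)$, such that
\[
|W|^2W=2+F_1+F_2
\]
and, with space-time norms taken over one period,
\begin{align}
\|W_j\|_{L^3_{s,y}}+\|F_i\|_{L^1_{s,y}}&\les1,\label{p1}\\
\|F_i\|_{L^1_sL^2_y}&\les N^{0+},\label{p2}\\
\|\DD_0F_1\|_{L^1}+\|\DD_\theta F_2\|_{L^1}&\les N^{-\frac12+}.\label{p3}
\end{align}
\end{lemma}

\begin{proof}
Let $\E$ denote the average over $\theta$. By Markov's inequality, it suffices to prove the finitely many bounds on average. We repeatedly use that
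\begin{equation}\label{avg}
\E\int_0^{2\pi}g_1(s)g_2(s-\theta)\,ds=\frac1{2\pi}\int_0^{2\pi}g_1\,ds\int_0^{2\pi}g_2\,ds
\end{equation}
for periodic $g_1,g_2$.

Put $X_{\alpha\beta}=U^\alpha\cj U^\beta$. Since $\|K(s)\|_{L^2}=1$, H\"older's inequality gives
\begin{gather*}
\|U(s)\|_{L^3}^3=\|K(s)\|_{L^3}^6\le\|K(s)\|_{L^4}^4,\\
\|X_{\alpha\beta}(s)\|_{L^2}\le\|K(s)\|_{L^6}^6\quad\text{if }\alpha+\beta\le3,\\
\|X_{\alpha\beta}(s)\|_{L^2}^2\le\|K(s)\|_{L^4}^8\le\|K(s)\|_{L^6}^6\quad\text{if }\alpha+\beta\le2 .
\end{gather*}
By \eqref{Str}, the time integral of the first line is $O(1)$, and those of the other two are $N^{0+}$.

Each term $W_{j_1}W_{j_2}\cj{W_{j_3}}$ of $|W|^2W$ has the form
\[
X_{\alpha\beta}(s,y')\,X_{\alpha'\beta'}(s-\theta,y''),
\]
with $\alpha,\alpha'\le2$, $\beta,\beta'\le1$, $\alpha+\alpha'\ge2$, and $\beta+\beta'\ge1$. We sort these terms into three classes:
\begin{itemize}
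\item[(I)] $\alpha-\beta=1$;
\item[(II)] $\alpha-\beta\ne1$ and $\alpha'-\beta'=1$;
\item[(III)] all the others.
\end{itemize}
Class (III) consists of multiples of $W_1^2\cj{W_2}$, $W_1^2|W_2|^2$, $W_2^2\cj{W_1}$, $W_2^2|W_1|^2$, and the term $2W_1W_2\cj{W_3}=2|W_1W_2|^2$. Let $F_2$ be the sum of class (II), and let $F_1=|W|^2W-2-F_2$. Then \eqref{p1} and \eqref{p2} follow from \eqref{avg} and the bounds above. It remains to prove \eqref{p3}.

\smallskip\noindent
$\bullet$ {\bf Classes (I) and (II).}
For a term of class (I), we estimate the $y''$-factor in $L^2$. By \eqref{avg}, the average of the $L^1$-norm of its image under $\DD_0$ is at most
\[
N^{0+}\int_0^{2\pi}\|S(-s)X_{\alpha\beta}(s)\|_{L^1(\T^2)}\,ds .
\]
If $X_{\alpha\beta}=U$, the integrand is $N^{-1+}$. If $X_{\alpha\beta}=|U|^2U$, it equals $\|\xi(s)\|_{L^1(\T)}^2$, where $\xi=S(-s)(|K|^2K)$.

The phase $n^2-n_1^2+n_2^2-n_3^2$, with $n=n_1-n_2+n_3$, is unchanged when all four frequencies are shifted by one. Thus
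\[
e^{iz}\xi=S(-s)(|\wt K|^2\wt K),
\]
where $\wt K$ is defined like $K$ but with $2\le n\le N+1$. Since $|\wt K-K|\le2N^{-1/2}$, we obtain
\[
\|(e^{iz}-1)\xi\|_{L^2}\les N^{-\frac12}\|K(s)\|_{L^6}^3,\qquad\|\xi\|_{L^2}=\|K(s)\|_{L^6}^3 .
\]
Splitting $\T$ at distance $N^{-1/2}$ from the origin and applying the Cauchy-Schwarz inequality gives $\|\xi\|_{L^1}^2\les N^{-1/2}\|K(s)\|_{L^6}^6$. Hence class (I) contributes $N^{-1/2+}$ to \eqref{p3}. Class (II) is treated in the same way, with $\DD_\theta$ in place of $\DD_0$ and the roles of $y'$ and $y''$ exchanged.

\smallskip\noindent
$\bullet$ {\bf Class (III).}
Write $|W_1W_2|^2-1=(|W_1|^2-1)|W_2|^2+(|W_2|^2-1)$. After subtracting $2$, class (III) is then a sum of products of a factor $Z\in\{U^2,|U|^2-1\}$ and a factor $X=X_{\alpha\beta}$ with $\alpha+\beta\le2$. We treat $Z(s,y')X(s-\theta,y'')$, the other order being symmetric. Expand
\[
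S(-s)Z(s)=\sum_{\tau\in\Z}e^{i\tau s}Z_\tau,\qquad S(-s)X(s)=\sum_{\tau\in\Z}e^{i\tau s}X_\tau .
\]
Up to the unitary operator $S(-\theta)$ in $y''$, the image of the product under $\DD_0$ is $2\pi\sum_\tau e^{i\tau\theta}Z_\tau\otimes X_{-\tau}$. By Parseval's identity in $\theta$, the average of its squared $L^2$-norm is
\[
\les\sup_\tau\|Z_\tau\|_{L^2}^2\sum_\tau\|X_\tau\|_{L^2}^2\les N^{0+}\sup_\tau\|Z_\tau\|_{L^2}^2 .
\]

Let $\Gamma=\{1,\dots,N\}^2$. We have $\ft Z_\tau(k)=N^{-2}r_\tau(k)$, where
\[
r_\tau(k)=\begin{cases}
\#\{n\in\Gamma:\ k-n\in\Gamma,\ 2n\cdot(k-n)=\tau\},&Z=U^2,\\
\ind_{k\ne0}\,\#\{n\in\Gamma:\ n+k\in\Gamma,\ -2n\cdot k=\tau\},&Z=|U|^2-1 .
\end{cases}
\]
The points counted lie on a circle or a line, so $r_\tau(k)\le2N$. Moreover, $\sum_kr_\tau(k)$ is at most the number of pairs $(n,k)$ with $n\in\Gamma$, $0<|k|\les N$, and $n\cdot k$ prescribed. If, say, $k_1\ne0$, then fixing $(n_2,k_2)$ determines the nonzero integer $n_1k_1$. By the divisor bound there are $N^{2+}$ such pairs. Therefore $\|Z_\tau\|_{L^2}^2\les N^{-4}\cdot N\cdot N^{2+}=N^{-1+}$, and class (III) also contributes $N^{-1/2+}$.
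\end{proof}

\subsection{Proof of Proposition \ref{PROP:pulse}}
Approximate $-\ld b|b|^{-2/3}$ in $L^3$ by a trigonometric polynomial $a$, and put $a_3=|a|^2a$. It suffices to construct, as $N\to\infty$, functions $w$ supported in $\{0\le t\le o(1)\}$ and times $t_N=o(1)$ such that
\begin{equation}\label{goal}
\|w\|_{L^3}^3\le C_d\|a\|_{L^3}^3+o(1),\qquad\|\RR(w)+\ld\,\delta_{t_N}\otimes a_3\|_\MM=o(1).
\end{equation}
A translation in time then gives the proposition. We choose
\begin{equation}\label{par}
\s=\lfloor N^{\frac54}\rfloor,\qquad\ell=\lceil\log N\rceil,\qquad4\pi\ell\s A^3=1,\qquad t_N=2\pi\ell\s^{-2}.
\end{equation}

\smallskip\noindent
{\bf Step 1: Switching the waves on and off.}
Let $J_0=[0,2\pi\ell]$ and $J_\theta=\theta+J_0$, and define
\[
W^\circ=\ind_{J_0}(W_1+W_3)+\ind_{J_\theta}W_2 .
\]
Then $LW^\circ$ consists only of the jumps at the endpoints. By \eqref{focus} and \eqref{p1},
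\begin{equation}\label{W0}
\|LW^\circ\|_\MM\les N^{-1+},\qquad\|W^\circ\|_{L^3}^3\les\ell .
\end{equation}
To absorb the nonlinearity, set
\[
Y(s)=-i\ind_{J_0}\int_0^sS(s-s')\big(2+F_1(s')\big)ds'-i\ind_{J_\theta}\int_\theta^sS(s-s')F_2(s')\,ds' .
\]
By periodicity,
\[
LY=\ind_{J_0}(2+F_1)+\ind_{J_\theta}F_2-\ell\,\delta_{2\pi\ell}\otimes(4\pi+\DD_0F_1)-\ell\,\delta_{\theta+2\pi\ell}\otimes\DD_\theta F_2 .
\]
The sum of the first two terms agrees with $|W^\circ|^2W^\circ$ outside two intervals of length at most $2\pi$. Hence \eqref{p1} and \eqref{p3} give
\begin{equation}\label{LY}
LY=|W^\circ|^2W^\circ-4\pi\ell\,\delta_{2\pi\ell}\otimes1+E,\qquad\|E\|_\MM\les1 .
\end{equation}
By \eqref{p2} and Bernstein's inequality in four variables,
\begin{equation}\label{Y}
\|Y(s)\|_{L^2}\les N^{0+},\qquad\|\nabla Y(s)\|_{L^2}\les N^{1+},\qquad\|Y(s)\|_{L^3}\les N^{\frac23+}.
\end{equation}

\smallskip\noindent
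{\bf Step 2: Inserting the amplitude.}
Define $w=w_1+w_2$, where
\begin{align*}
w_1&=\s A\sum_k\ft a(k)\,e^{i(k\cdot x-|k|^2t)}\,W^\circ\big(\s^2t,\s(x-2kt)\big),\\
w_2&=\ld\s A^3a_3(x)\,Y(\s^2t,\s x).
\end{align*}
These functions are supported in $\{0\le t\le2t_N\}$. We compare $w$ with
\[
w_0=\s A\,a(x)\,W^\circ(\s^2t,\s x).
\]
Divide $\T^d$ into cubes of side $2\pi/\s$. On each cube the Lipschitz function $|a|^3$ is constant up to $o(1)$. By \eqref{W0} and \eqref{par},
\[
\|w_0\|_{L^3}^3\le\s A^3\big(\|a\|_{L^3}^3+o(1)\big)\|W^\circ\|_{L^3}^3\le C_d\|a\|_{L^3}^3+o(1).
\]

In the rest of the proof, constants may depend on $a$. The shifts $2\s kt$ in $w_1$ have size $O(\s t_N)$, and $\|\nabla W^\circ(s)\|_{L^3}\les N\|W^\circ(s)\|_{L^3}$ by Bernstein's inequality. Thus
\[
\|w_1-w_0\|_{L^3}\les N\s t_N\les N^{-\frac14+}.
\]
By \eqref{Y}, we also have $\|w_2\|_{L^3}\les t_N^{1/3}N^{2/3+}\les N^{-1/6+}$. This proves the first bound in \eqref{goal}, and shows that
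\begin{equation}\label{cube}
\big\||w|^2w-|w_0|^2w_0\big\|_{L^1}=o(1).
\end{equation}

\smallskip\noindent
{\bf Step 3: The error.}
The substitution $(s,y)=(\s^2t,\s x)$ multiplies $\MM$-norms by $\s^{-2}$. By Galilean invariance of $L$ and \eqref{W0},
\begin{equation}\label{cost}
\|Lw_1\|_\MM\les\s A\,N^{-1+}\les\s^{\frac23}N^{-1+}\les N^{-\frac16+}.
\end{equation}
Next, with $Y$ and its derivatives evaluated at $(\s^2t,\s x)$,
\[
Lw_2=\ld\s^3A^3a_3\,LY+\ld\s A^3\big(2\s\nabla a_3\cdot\nabla Y+Y\Delta a_3\big).
\]
By \eqref{Y}, the second term has $L^1$-norm $\les t_N\s N^{1+}\les N^{-1/4+}$. By \eqref{LY} and \eqref{par}, the first term equals
\[
\ld|w_0|^2w_0-\ld\,\delta_{t_N}\otimes a_3
\]
up to an error of $\MM$-norm $\les\s A^3\les\ell^{-1}$. Together with \eqref{cube} and \eqref{cost}, this gives the second bound in \eqref{goal}.\qed

\begin{remark}\label{REM:num}
The waves follow the amplitude $a$ only if $\s\gg N$. A wave that focuses in $D$ variables has switching cost $\s^{2/3}N^{-D/2+}$ in \eqref{cost}. The two requirements are compatible when $D\ge2$. Since $W_1$ and $W_2$ depend on different variables, we need $d\ge4$.
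\end{remark}

\section{Non-uniqueness}\label{SEC:flex}

We first show that pulses can cancel a fixed proportion of any error.

\begin{lemma}\label{LEM:step}
Let $u\in L^3(\R\times\T^d)$, and let $\mu\in\MM$ be supported in $\{0\le t\le T\}$. Then there is $w\in L^3(\R\times\T^d)$, supported in $\{0\le t\le T\}$, such that
\[
\|w\|_{L^3}^3\le C_d\|\mu\|_\MM,\qquad\|\RR(u+w)-\RR(u)-\mu\|_\MM\le\tfrac18\|\mu\|_\MM .
\]
\end{lemma}

\begin{proof}
We may assume that $\mu\ne0$. We show that the error can be made arbitrarily small. By density, we may then take $\mu$ to be the sum of a smooth function on $[0,T]\times\T^d$ and finitely many terms $\delta_{s_i}\otimes c_i$ with smooth $c_i$.

Partition $[0,T]$ into $n$ intervals $I_j$ of equal length, with midpoints $t_j$. Let $b_j=\mu(I_j)$, viewed as a function of $x$, so that $\sum_j\|b_j\|_{L^1}\le\|\mu\|_\MM$. Define
\[
\mu'=\sum_j\delta_{t_j}\otimes b_j,\qquad z(t)=-i(\mu-\mu')\big((-\infty,t]\big).
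\]
Then $z$ vanishes outside $[0,T]$, and $Lz=\mu-\mu'+\Delta z$. On each $I_j$, the norm $\|z(t)\|_{C^2}$ is $O(1/n)$, except on the boundedly many intervals containing some $s_i$, where it is $O(1)$. Hence $\|z\|_{L^3}+\|\Delta z\|_{L^1}\to0$ as $n\to\infty$. With $\wt u=u+z$, we can fix $n$ so large that $\|z\|_{L^3}$ and
\[
\|\RR(\wt u)-\RR(u)-(\mu-\mu')\|_\MM
\]
are as small as we wish.

For small $\rho$, let $w_j$ be the pulse of Proposition \ref{PROP:pulse} for $b_j$, translated to the time $t_j$. These pulses have disjoint supports inside $(0,T)$. Their sum $w'$ therefore satisfies
\[
\|w'\|_{L^3}^3\le C_d\|\mu\|_\MM+n\rho,\qquad\|\RR(w')-\mu'\|_\MM\le n\rho .
\]
Finally,
\[
|\RR(\wt u+w')-\RR(\wt u)-\RR(w')|\les|\wt u|\,|w'|\,(|\wt u|+|w'|).
\]
The right-hand side tends to $0$ in $L^1$ as $\rho\to0$, since $w'$ is bounded in $L^3$ and the $L^3$-norm of $\wt u$ on the support of $w'$ tends to $0$. The function $w=z+w'$ has the required properties.
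\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}]
Let $\mu=i\delta_0\otimes u_0-i\delta_T\otimes u_1$ and $u^{(0)}=0$. Given $u^{(k)}$, apply Lemma \ref{LEM:step} to $u^{(k)}$ and $\mu-\RR(u^{(k)})$, and set $u^{(k+1)}=u^{(k)}+w$. By induction,
\[
\|\mu-\RR(u^{(k)})\|_\MM\le8^{-k}\|\mu\|_\MM,\qquad
\|u^{(k+1)}-u^{(k)}\|_{L^3}\les2^{-k}\|\mu\|_\MM^{\frac13}.
\]
Thus $u^{(k)}$ converges in $L^3$ to a function $u$, supported in $\{0\le t\le T\}$, with $\|u\|_{L^3}^3\les\|\mu\|_\MM$. The cubic terms converge in $L^1$, and so $\RR(u)=\mu$ in $\DD'(\R\times\T^d)$.

In particular, $u$ is a distributional solution on $(0,T)$. Each coefficient $\ft u(t,n)$ vanishes outside $[0,T]$, and it jumps by $\ft u_0(n)$ at $t=0$ and by $-\ft u_1(n)$ at $t=T$. These coefficients are uniformly bounded by \eqref{coef}. Therefore $u(0^+)=u_0$ and $u(T^-)=u_1$ in $\DD'(\T^d)$.
\end{proof}

\end{document}
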